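\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sG}{\mathsf G}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\gap}{\texttt{gap}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
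\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Boundary conditions and the exact rate of slow mixing]{Boundary conditions and the exact rate of slow mixing for 2D Potts models at discontinuous phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the critical $q$-state Potts model on an $n\times n$ box, with an arbitrary set of boundary vertices colored red and the others left free. Gheissari and Lubetzky showed, for large $q$, that Swendsen--Wang dynamics is exponentially slow under some of these boundary conditions and not under others.

We determine the exponential rate for all of them and for every $q>4$. Along subsequences, the boundary condition is summarized by one bounded function $\theta$ on the boundary of the unit square, and $\tmix=\exp((\Delta+o(1))n)$, where $\Delta$ is the largest barrier of the capillarity functional with contact energy $\theta$. For finitely many red arcs, $\Delta$ is given by a finite formula involving chord diagrams. For instance, red-free-red-free has $\Delta=\nu(1,1)-\nu(1,0)$, where $\nu$ is the inverse correlation length. For a homogeneous, partly red boundary, the bottleneck disappears exactly at the corner-filling threshold. The proofs also give the Wulff--Winterbottom large deviation principle for every $q>4$.
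\end{abstract}

\maketitle

\section{Introduction}

The $q$-state Potts model gives each coloring of the vertices of a graph a weight $e^{\beta}$ per monochromatic edge. It is the standard example of a first-order phase transition driven by temperature, and it is usually analyzed through the random cluster (FK) model with $p=1-e^{-\beta}$ \cite{ES}. On $\Z^2$ the transition occurs at $p_c=\sqrt q/(1+\sqrt q)$ \cite{BD}. It is continuous for $q\le4$ \cite{DST} and discontinuous for $q>4$ \cite{DGHMT}, where a disordered (free) phase coexists with the ordered (wired) one.

Coexistence can slow down the Swendsen--Wang dynamics \cite{SW}. On the $n\times n$ torus its mixing time is at least $e^{cn}$ \cite{BCT,GLa}, whereas on a box with free or red boundary it is at most $\exp(n^{o(1)})$ for large $q$ \cite{GLa}. Gheissari and Lubetzky \cite{GLb} began to classify the boundary conditions in between. For large $q$, they showed that four well-separated arcs, alternately red and free, force $\tmix\ge e^{cn}$, while two arcs give $\tmix\le\exp(O(\sqrt{n\log n}))$. They expected the same for all $q>4$. Their work leaves open the value of the rate, and the behavior under general boundary conditions.

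For the low-temperature Ising model, the exact rate is known under free boundary conditions \cite{Mar,CGMS}, there are bounds for mixed ones \cite{AY}, and mixing under plus boundary was recently shown to be polynomial \cite{GG}. For the critical Potts model, order-disorder interfaces were treated at large $q$ in \cite{MMRS}. Dober, Glazman and Ott \cite{DGOa,DGOb} have since obtained their Brownian scaling limit, and proved wetting, for all $q>4$.

Here we find the exponential rate of $\tmix$ for every red/free boundary condition and every $q>4$; Table~\ref{tab} lists some special cases. Let $\Lambda=[0,1]^2$ and $\Lambda_n=n\Lambda\cap\Z^2$. Let $\phi^0$ be the free critical FK measure on $\Z^2$, and set
\[
\nu(x)=-\lim_{n\to\infty}\tfrac1n\log\phi^0(0\leftrightarrow\lfloor nx\rfloor),\qquad \tau=\tfrac12\nu,\qquad \tau_0=\tau(1,0).
\]
The norm $\tau$ will turn out to be the order-disorder surface tension. The macroscopic state of the system is its \emph{profile} (Definition~\ref{def:profile}), which records the region $U\subset\Lambda$ occupied by the ordered phase. Given $\theta:\partial\Lambda\to[-\tau_0,\tau_0]$, a set $U$ of finite perimeter, with outer normal $\mathbf n$ and boundary trace $\tr U$, has energy
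\[
\cE_\theta(U)=\int_{\partial U\cap\Lambda^\circ}\tau(\mathbf n)+\int_{\partial\Lambda}\theta\,\tr U .
\]
We identify sets with their indicators in $L^1(\Lambda)$, and put $\cE_\theta=\infty$ on the rest of $L^1(\Lambda)$. Let $\Phi(U,V)$ be the infimum of the levels $h$ for which $U$ and $V$ lie in the same connected component of $\{\cE_\theta\le h\}$. The \emph{barrier} of $\cE_\theta$ is
\begin{equation}\label{eq:barrier}
\Delta(\theta)=\sup_{U,V}\big[\Phi(U,V)-\max\{\cE_\theta(U),\cE_\theta(V)\}\big],
\end{equation}
where $U,V$ range over sets of finite energy.

\begin{table}
\begin{tabular}{ll}
\toprule
Boundary condition & $\Delta=\lim\frac1n\log\tmix$\\
\midrule
Free, red, or Dobrushin & $0$\\
All arc endpoints on one side & $0$\\
Red-free-red-free on the four sides & $\nu(1,1)-\nu(1,0)$\\
Homogeneous, with contact energy $\theta$ & positive if and only if $|\theta|<\nu(1,1)/4$\\
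\bottomrule
\end{tabular}
\medskip
\caption{Special cases of Theorems~\ref{thm:1}--\ref{thm:3}, valid for all $q>4$.}\label{tab}
\end{table}

\begin{maintheorem}[Arbitrary b.c.]\label{thm:1}
Let $q>4$ and let $A_n\subset\partial\Lambda_n$ be any sequence of sets. Consider the critical model on $\Lambda_n$ that is red on $A_n$ and free on the rest of $\partial\Lambda_n$. Every subsequence has a further subsequence along which, for some measurable $\theta:\partial\Lambda\to[-\tau_0,\tau_0]$, the profile satisfies a large deviation principle at speed $n$ with good rate function $\cE_\theta-\min\cE_\theta$. Along any subsequence for which this holds, the Swendsen--Wang dynamics has
\[
\tmix=\exp\big((\Delta(\theta)+o(1))\,n\big).
\]
\end{maintheorem}

We call $\theta$ the \emph{contact energy} of the boundary condition. For finitely many arcs no subsequence is needed, and \eqref{eq:barrier} reduces to a finite problem. Fix $2m$ distinct points of $\partial\Lambda$. For a perfect matching $\sM$ of these points, let $|\sM|=\sum_{\{x,y\}\in\sM}\tau(x-y)$. Two chords \emph{cross} if their endpoints interlace along $\partial\Lambda$, and crossings are allowed. Two matchings are \emph{adjacent} if one arises from the other by replacing two crossing chords with another pairing of their four endpoints. Let $\Psi(\sM,\sM')$ be the minimum, over paths of matchings from $\sM$ to $\sM'$, of the largest length on the path.

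\begin{maintheorem}[Piecewise b.c.]\label{thm:2}
Let $q>4$, and let the arcs between the $2m$ points be alternately red and free, up to $o(n)$ vertices. Then $\tmix=\exp((\Delta+o(1))n)$, where
\[
\Delta=\max_{\sM,\sM'}\big[\Psi(\sM,\sM')-\max\{|\sM|,|\sM'|\}\big].
\]
In particular, for four points $a,b,c,d$ in cyclic order,
\[
\Delta=\tau(a-c)+\tau(b-d)-\max\big\{\tau(a-b)+\tau(c-d),\ \tau(b-c)+\tau(d-a)\big\}.
\]
\end{maintheorem}

At the other extreme are boundary conditions that mix red and free vertices on a microscopic scale. Periodic patterns have constant contact energy (Remark~\ref{rem:periodic}).

\begin{maintheorem}[Homogeneous b.c.]\label{thm:3}
Let $q>4$ and suppose that the contact energy $\theta$ is constant. If $|\theta|<\nu(1,1)/4$ then $\tmix\ge e^{cn}$ for some $c>0$ and all large $n$. If $|\theta|\ge\nu(1,1)/4$ then $\tmix=e^{o(n)}$.
\end{maintheorem}

The threshold $\nu(1,1)/4$ is the point at which a droplet of the favored phase can grow from a corner at no cost.

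\begin{remark}
We prove Theorems~\ref{thm:1}--\ref{thm:3} for the FK Glauber dynamics and all real $q>4$, and transfer them to Swendsen--Wang dynamics by \cite{Ul}. Theorem~\ref{thm:1} extends to the critical window $p=p_c+O(1/n)$; see Remark~\ref{rem:window}.
\end{remark}

\begin{remark}
Our results concern the exponential scale. When $\Delta=0$ they give only $\tmix=e^{o(n)}$, which is weaker than the bounds of \cite{GLa,GLb} in the cases treated there. Also, whether the formula of Theorem~\ref{thm:2} is positive in a given example depends on the shape of $\nu$. If the unit ball of $\nu$ is strictly convex, then $\Delta>0$ exactly when there are at least four points and they do not all lie on one side (Corollary~\ref{cor:dichotomy}). We do not prove strict convexity, and Theorems~\ref{thm:1}--\ref{thm:3} do not assume it.
\end{remark}

The only input specific to $q>4$ is exponential decay of connectivities in the pure phases. From it we deduce in \S\ref{sec:decay} that the profile is almost everywhere pure, and that pieces can be exchanged between two configurations at subexponential cost if their phases match along the cut. These two facts determine both the rate function (\S\ref{sec:tension}) and the spectral gap (\S\ref{sec:mixing}). Theorems~\ref{thm:2} and~\ref{thm:3} are derived in \S\ref{sec:examples}.

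Several of the tools are classical. The quantity \eqref{eq:barrier} is the critical depth of \cite{HKS}, with $n$ in the role of the inverse temperature. The $L^1$ approach to phase coexistence is due to \cite{Bod,CP}, and to \cite{BIV} for boundary effects; it rests there on a coarse-graining that is valid under all boundary conditions, which we replace by a four-arm estimate. We also borrow complementary canonical paths from \cite{JS}, periodization by reflections from \cite{FL}, the blow-up method from \cite{FM}, and the idea of interpolating between nearby sets from min-max theory \cite{Pitts}.

\section{Preliminaries}

Throughout, $q>4$ is fixed and $p=p_c$. The constants $c,C>0$ depend only on $q$ and may change from line to line. Squares and rectangles are axis-parallel, and distances and diameters are taken in the supremum norm.

\subsection{The Potts and FK models}
The FK measure on a finite graph gives $\omega\in\{0,1\}^E$ a weight $p^{|\omega|}(1-p)^{|E|-|\omega|}q^{k(\omega)}$. Here $|\omega|$ is the number of open edges, and $k(\omega)$ is the number of clusters after the wirings of the boundary condition are applied. Coloring $A_n$ red corresponds to wiring $A_n$ into one class, and we denote the resulting measure by $\pi$. Elsewhere, paths and clusters refer to $\omega$ alone, without the wirings. We use the FKG inequality, monotonicity in boundary conditions, the domain Markov property and planar duality as in \cite{Gr}.

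\subsubsection*{Finite energy}
Changing the states of $N$ edges, or the wiring of $N$ vertices, changes the probability of a configuration by a factor of at most $C^N$.

\subsubsection*{The two phases}
Let $\phi^0,\phi^1$ be the free and wired measures on $\Z^2$. By \cite{DST,DGHMT},
\begin{equation}\label{eq:decay}
\phi^0\big(0\leftrightarrow\partial[-r,r]^2\big)\le e^{-cr},
\end{equation}
and the same holds for dual connections under $\phi^1$. By FKG, the limit $\nu$ exists, is a norm invariant under the symmetries of $\Z^2$, and satisfies $\phi^0(0\leftrightarrow z)\le e^{-\nu(z)}$.

\subsubsection*{Sets of finite perimeter}
We write $\Per(U;O)$ for the perimeter of $U$ in $O$, and $\Per_\tau(U;O)$ for the perimeter weighted by a norm $\tau$. We omit $O$ when it is the whole plane. We use the following standard facts \cite{AFP,Mag}. Perimeters are lower semicontinuous and submodular. At almost every point of its reduced boundary, a set of finite perimeter blows up to a half-plane. Such a set is an $L^1$ limit of polygonal sets whose weighted perimeters and traces also converge.

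\subsubsection*{Large deviations}
All large deviation principles (LDPs) are at speed $n$. A rate function is \emph{good} if its sublevel sets are compact.

\begin{fact}[{\cite[Lemma 3.3 and Theorem 3.7]{FK}}]\label{fact:ldp}
Let $u_n$ be random elements of a Polish space. Suppose that for all $L,\delta>0$ there is a compact set $K$ with $\mathbb P(\dist(u_n,K)>\delta)\le e^{-Ln}$ for large $n$. Then a subsequence satisfies an LDP with a good rate function.
\end{fact}

\subsection{Markov chain mixing times}
The FK Glauber dynamics resamples a uniformly chosen edge given all the others. For a set of edges $B$, let $\E_B$ be the conditional expectation under $\pi$ given the edges outside $B$. With norms taken in $L^2(\pi)$, set
\[
\cD(f)=\sum_e\|f-\E_{\{e\}}f\|^2,\qquad \gap=\inf_f\frac{\cD(f)}{|E|\Var_\pi f}.
\]
A Swendsen--Wang step opens each monochromatic edge with probability $p$ and recolors the resulting clusters uniformly, keeping those that meet $A_n$ red. Its spectral gap lies between $\gap$ and $C|E|\log|E|\cdot\gap$ \cite{Ul}; see \cite[\S2.2]{GLb} for the case of red boundary vertices. For both chains, $\tmix$ and the inverse gap agree up to a factor polynomial in $n$. It is therefore enough to estimate $\gap$.

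\begin{lemma}\label{lem:block}
If $B$ lies in a square of side $r$, then $\|f-\E_Bf\|^2\le e^{Cr}\cD(f)$.
\end{lemma}

\begin{proof}
This is the usual cut-width bound; cf.\ \cite[\S4.1]{GLb}. We may take $B$ to be all the edges of $\Lambda_n$ in the square and, by finite energy, assume free boundary conditions on $B$. Pass from $\omega$ to $\omega'$ one edge at a time in lexicographic order. Each hybrid $\eta$ and its complementary hybrid $\eta'$ satisfy $\pi(\omega)\pi(\omega')\le q^{Cr}\pi(\eta)\pi(\eta')$, and the canonical paths method applies.
\end{proof}

\section{Consequences of exponential decay}\label{sec:decay}

\subsection{The profile}
Let $\ell=\lfloor n^{1/3}\rfloor$ and $s=\lfloor n^{1/4}\rfloor$. Tile the plane by closed lattice squares of side $\ell$, called \emph{cells}, and let $T^+$ be the $3s$-neighborhood of a cell $T$.

\begin{definition}\label{def:profile}
Let $\omega$ be a configuration on a box containing $T^+$. The cell $T$ is \emph{wired} if $T^+$ contains no dual path of diameter at least $s$, and \emph{free} if $T^+$ contains no open path of diameter at least $s$. The \emph{profile} $u_\omega(x)$ equals $1$ if $nx$ lies in a wired cell, $0$ if it lies in a free cell, and $\frac12$ otherwise.
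\end{definition}

Every lattice square of side $2s$ is crossed by an open or a dual path. Hence a wired cell never meets a free cell, even one from a different tiling.

\begin{proposition}\label{prop:pure}
For all $\delta,L>0$ there is an integer $K$ with the following property. Let $S_n$ be squares of side $R$, with $R/n$ bounded away from $0$ and $\infty$, and with arbitrary boundary conditions. Divide $S_n$ into $K^2$ equal subsquares. For large $n$, with probability at least $1-e^{-LR}$, there is a function $v$, equal to $0$ or $1$ on each subsquare, with
\[
\int_{S_n}|u_\omega(x/n)-v(x)|\,dx\le\delta R^2 .
\]
\end{proposition}

The proof needs two estimates in the same setting. Let $X(\omega)$ be the sum of the diameters of all open clusters and all dual clusters in $S_n$ that have diameter at least $s$.

\begin{lemma}\label{lem:diam}
For large $n$ and all $x$, the probability that $X\ge x$ is at most $e^{CR-cx}$.
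\end{lemma}

\begin{proof}
Under free boundary conditions, reveal the open clusters one at a time. Given those already revealed, the remaining edges are dominated by $\phi^0$. By \eqref{eq:decay}, the diameter $D$ of the next cluster satisfies $\E\exp(cD\mathbf 1_{D\ge s})\le1+e^{-cs}$ conditionally on the past. So the contribution $X'$ of the open clusters has $\E e^{cX'}\le2$ for large $n$. The same holds for the dual clusters under wired boundary conditions. Changing the boundary condition costs $e^{CR}$.
\end{proof}

A box has \emph{four arms to distance $d$} if there are four paths, alternately open and dual, from its interior to distance $d$ from it.

\begin{lemma}\label{lem:arms}
Let $b_1,\dots,b_k$ be lattice boxes of side at most $\rho$ whose $d$-neighborhoods are disjoint and contained in $S_n$, where $d\ge2s$. The probability that each of them has four arms to distance $d$ is at most $\exp(CR+Ck\rho-ckd)$.
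\end{lemma}

\begin{proof}
Fix the arms, and keep of each only the part after its last exit from its box. Call the edges of $b_i$ with an endpoint on $\partial b_i$ its \emph{ring}. Open all the rings, and then close them one at a time. Let $N$ be the number of open clusters containing one of the open arms, and define $N^*$ likewise for the dual arms. During this process $N$ does not decrease and $N^*$ does not increase.

Consider the step at which ring $i$ is closed. Before it the two open arms of $b_i$ are connected, and after it the two dual arms are connected. If the open arms become disconnected, then $N$ increases. Otherwise they are joined by an open path outside $b_i$. By planarity the dual arms were then disconnected before the step, so $N^*$ decreases.

Thus the final value of $N$ and the initial value of $N^*$ sum to at least $k$. So $X\ge kd/4$ either with all rings closed or with all rings open. The rings contain at most $Ck\rho$ edges, and we conclude by finite energy and Lemma~\ref{lem:diam}.
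\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pure}]
By Lemma~\ref{lem:diam}, there is $L'$ such that $X\le L'R$ except with probability $e^{-2LR}$. Call a cluster \emph{giant} if its diameter is at least $\epsilon R$. The cells $T$ for which $T^+$ meets a non-giant cluster of diameter at least $s$ have total area at most $CL'R(\epsilon R+\ell^2/s)$. Choose $\epsilon$ so that this is below $\delta R^2/4$ for large $n$. Apart from these cells, and the cells near its boundary, a subsquare meeting no giant dual cluster consists of wired cells. Likewise, one meeting no giant open cluster consists of free cells.

It remains to treat subsquares meeting giant clusters of both kinds. Use the loop representation of $\omega$, with the edges outside $S_n$ closed, and let $\mathcal L$ be the union of the loops of diameter at least $\epsilon R$. Two distinct clusters are separated by a loop enclosing one of them, so each such subsquare meets $\mathcal L$. We show that the subsquares meeting $\mathcal L$ are unlikely to have area above $\delta R^2/2$.

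Let $M$ be a large constant, $J=\lceil4M^2/\delta\rceil$, and $K=K_0M^J$. For $0\le j\le J$, let $\mathcal A_j$ be the union of the squares of the grid of mesh $r_j=R/(K_0M^j)$ that meet $\mathcal L$. These sets decrease, so $|\mathcal A_j\setminus\mathcal A_{j+1}|\le R^2/J$ for some $j<J$. Put $r=r_j$, and call a square of mesh $r$ \emph{full} if all its $M^2$ children meet $\mathcal L$. The squares of $\mathcal A_j$ that are not full have area at most $M^2R^2/J\le\delta R^2/4$. Hence, if $|\mathcal A_J|>\delta R^2/2$ and $K_0$ is large, there are $k=\lceil\delta R^2/(32r^2)\rceil$ full squares at distance at least $r$ from each other and from $\partial S_n$.

Each full square contains the center of a box of side at most $5r/M$ with four arms to distance $r/40$. To see this, cut the loops of $\mathcal L$ into consecutive arcs of diameter between $r/10$ and $r/5$. For large $K_0$, every loop has at least four arcs. The closed $r/M$-neighborhoods of the arcs cover the square, and none of them meets two opposite sides. By Lebesgue's covering theorem \cite{HW}, some point $z$ of the square lies in three of them. Two of these three arcs are not consecutive on a loop. So the annulus around $z$ with radii $r/M$ and $r/20$ is crossed by four disjoint loop segments, and the paths running alongside them give the four arms.

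There are $n^{O(1)}$ choices for $j$ and the boxes, since $k$ is bounded. For large $M$, Lemma~\ref{lem:arms} bounds the probability of each choice by $\exp(CR-ckr)\le\exp(CR-c\delta K_0R)$. Take $K_0$ large.
\end{proof}

A \emph{system} is a sequence of lattice squares, each with a set of wired boundary vertices, that converge to a square when rescaled by $1/n$. By Proposition~\ref{prop:pure} and Fact~\ref{fact:ldp}, the profiles of any countable family of systems satisfy LDPs in $L^1$ along a common subsequence. The rate functions are good, and finite only on indicators of sets. The region where $u_\omega=\frac12$ is negligible for these LDPs. Therefore the rate functions do not depend on the position of the tiling, and they transform covariantly under lattice isometries.

\subsection{Cutting and pasting}
Given sets $U_1,U_2$ and a rectangle $D$, let $U_1',U_2'$ be obtained by exchanging their parts inside $D$. Define their \emph{mismatch} by
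\[
m_D(U_1,U_2)=\liminf_{\delta\downarrow0}\delta^{-1}\big|\{x\in U_1\triangle U_2:\dist(x,\partial D)\le\delta\}\big|.
\]

\begin{proposition}\label{prop:exchange}
Let two systems, with rate functions $I_1$ and $I_2$, have the same vertices and the same wired vertices in $nD'$ for some neighborhood $D'$ of $D$. Then
\[
I_1(U_1')+I_2(U_2')\le I_1(U_1)+I_2(U_2)+C\,m_D(U_1,U_2).
\]
\end{proposition}

The exchange is an involution preserving $U_1\triangle U_2$, so the reverse inequality also holds. In particular, there is equality when the mismatch is zero.

The proposition follows from an approximate factorization of $\pi$, which we will also use for the dynamics. Partition the cells into a bounded number of groups, called \emph{faces}. The \emph{frame} $\Gamma$ is the set of cell sides in the box that separate different faces, and we assume that its length is $O(n)$. The \emph{sleeve} of a side $\sigma$ is the rectangle of width $4s$ whose axis is $\sigma$ shortened by $3s$ at each end. Distinct sleeves are disjoint. The two \emph{bands} of a sleeve are its parts at distance between $s$ and $2s$ from $\sigma$.

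A \emph{marking} assigns a type $t_\sigma\in\{0,1\}$ to some of the sides of $\Gamma$ whose sleeves lie in the box. Let $k$ be the number of unmarked sides. There are $e^{O(n/\ell)}=e^{o(n)}$ markings. Let $G$ be the event that both bands of every marked sleeve have a lengthwise crossing, open if $t_\sigma=1$ and dual if $t_\sigma=0$. These crossings exist whenever $\sigma$ borders a cell on which $u_\omega=t_\sigma$.

For $\omega\in G$, let $E_\sigma$ be the set of edges of the sleeve strictly between the two outermost such crossings, and let $\chi_\sigma$ be the restriction of $\omega$ to $E_\sigma$. For a face $Q$, let $\xi_Q$ be the restriction of $\omega$ to the remaining edges of $Q$, where an edge on $\Gamma$ belongs to the face above it or to its right. Then $\xi_Q$ determines the outermost crossings that lie in $Q$. So an element of $G$ is specified by choosing $\xi_Q$ separately in each face and then filling each $E_\sigma$ arbitrarily. Let $\phi_\sigma$ be the FK measure on $E_\sigma$, wired if $t_\sigma=1$ and free if $t_\sigma=0$.

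\begin{lemma}\label{lem:factor}
There are a constant $z$ and weights $w_Q$ such that, uniformly in $\omega\in G$,
\[
\pi(\omega)=z\,e^{O(k\ell)+o(n)}\prod_Qw_Q(\xi_Q)\prod_\sigma\phi_\sigma(\chi_\sigma).
\]
The weight $w_Q$ depends only on the graph, the wired vertices and the marking in the closed face $Q$.
\end{lemma}

\begin{proof}
Given $\xi=(\xi_Q)$, the boundary condition on $E_\sigma$ differs from that of $\phi_\sigma$ only at the $O(s)$ vertices at the two ends of the sleeve. There are $O(n/\ell)$ sleeves, so
\begin{equation}\label{eq:fill}
\pi(\omega)=e^{o(n)}\,\pi(\xi)\prod_\sigma\phi_\sigma(\chi_\sigma).
\end{equation}

The \emph{wall} of $\sigma$ consists of the edges of its sleeve with an endpoint on $\sigma$. Let $H_\sigma$ be the event that they are all in state $t_\sigma$. We claim that $\phi_\sigma(H_\sigma)=e^{O(s)}\phi^{t_\sigma}(H_\sigma)$, whatever the shape of $E_\sigma$. Suppose $t_\sigma=1$, the other case being dual. Write both probabilities as products, over the edges $e$ of the wall, of the probability that $e$ is open given that the previous edges are open. The $O(s)$ edges within distance $s$ of the ends contribute $e^{O(s)}$. For any other $e$, the conditioned $\phi_\sigma$ dominates the conditioned $\phi^1$. Under the latter, by FKG and \eqref{eq:decay}, there is an open circuit around $e$ within distance $s/2$ except with probability $e^{-cs}$. Inside the outermost such circuit the domination is reversed. So the two factors differ by at most $e^{-cs}$, which proves the claim.

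Summing \eqref{eq:fill} over the fillings in $H=\bigcap_\sigma H_\sigma$ now gives
\[
\pi(\xi)=e^{o(n)}\,\pi(\xi,H)\Big/\prod_\sigma\phi^{t_\sigma}(H_\sigma).
\]
On $H$, cut the box along $\Gamma$, giving each face its own copy of the walls and wiring the boundary separately in each face. Along a wall of type $0$ this creates a fixed number of isolated vertices. Along a wall of type $1$ it changes the number of clusters by $O(1)$. The other $O(k\ell)+o(n)$ vertices of $\Gamma$ cost a bounded factor each. Hence $\pi(\xi,H)$ is a constant times $e^{O(k\ell)+o(n)}\prod_Qw_Q(\xi_Q)$, where $w_Q(\xi_Q)$ is the total FK weight of the configurations on $Q$ that extend $\xi_Q$ and contain the walls.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exchange}]
Fix small $\delta,\eta>0$, and let $m_\delta$ be the quantity inside the $\liminf$ defining $m_D$. Take $\omega_1,\omega_2$ with profiles within $\eta$ of $U_1,U_2$. There are about $\delta n/\ell$ nested rectangles of cells that contain $nD$ and lie within distance $\delta n$ of it. Each gives a frame with two faces. Mark a side with type $t$ if both profiles equal $t$ on the cell just inside it. By averaging, one of these frames has $k\ell\le C(m_\delta+\eta/\delta)n+o(n)$.

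For a fixed frame and marking, exchange the data $\xi_Q$ of the inner face between the two configurations. This map is injective. By Lemma~\ref{lem:factor}, summed over the fillings, it preserves the product measure up to a factor $e^{O(k\ell)+o(n)}$. For any fillings, the new profiles are within $2\eta+C_D\delta+o(1)$ of $U_1',U_2'$. Sum over the $e^{o(n)}$ frames and markings and apply the LDPs. Then let $\eta\to0$ and $\delta\to0$, using lower semicontinuity.
\end{proof}

\section{Surface tension and contact energy}\label{sec:tension}

In this section we identify the rate function.

\begin{proposition}\label{prop:rate}
If the profile of a system on $\Lambda$ satisfies an LDP with rate function $I$, then $I=\cE_\theta-\min\cE_\theta$ for some $\theta:\partial\Lambda\to[-\tau_0,\tau_0]$. Moreover, $\theta=-\tau_0$ on any arc where all the vertices are wired, and $\theta=\tau_0$ on any arc where they are all free.
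\end{proposition}

Pass to a subsequence along which LDPs also hold for $\Lambda_n$ with all-free and all-wired boundary, and for the free systems on $[-N,N]^2$, $N\ge1$. By \eqref{eq:decay}, the rate functions of the free systems vanish at $\emptyset$.

\subsection{The bulk}
For a bounded set $U$, let $J(U)$ be its rate in any free system whose interior contains $\overline U$. Exchanging $U$ with $\emptyset$ between two such systems shows that $J$ is well defined, and invariant under translations and the symmetries of $\Z^2$. It is nonnegative, lower semicontinuous on uniformly bounded sets, and satisfies Proposition~\ref{prop:exchange}. In particular, for a rectangle $D$,
\begin{equation}\label{eq:cut}
J(U)=J(U\cap D)+J(U\setminus D)+O(m_D(U,\emptyset)),\qquad m_D(U,\emptyset)\le C\Per(D).
\end{equation}
We also have
\begin{equation}\label{eq:crude}
J(U)\le C\Per(U).
\end{equation}
Indeed, if $U$ is a finite union of rectangles, open the edges along the boundary of $nU$ and close those leaving it. This costs $e^{-Cn\Per(U)}$, and by \eqref{eq:decay} the profile is then close to $U$ with high probability. The general case follows by approximation and lower semicontinuity.

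\begin{proposition}\label{prop:bulk}
There is a norm $\hat\tau$, invariant under the symmetries of $\Z^2$, such that $J=\Per_{\hat\tau}$.
\end{proposition}

We first localize $J$. Call a horizontal or vertical line \emph{generic} for $U$ if $U$ and its mirror image in that line have zero mismatch along it. By Lebesgue differentiation, almost every line is generic.

\begin{lemma}\label{lem:local}
Let $J(U)<\infty$. To each rectangle $Q$ one can attach a number $e(U;Q)\ge0$, depending only on $U\cap Q$ and invariant under translations and lattice symmetries of the pair, such that:
\begin{enumerate}[(i)]
\item $e(U;Q)=J(U)$ if $\overline U\subset Q^\circ$;
\item $e(U;\cdot)$ is additive when a rectangle is cut along a generic line;
\item $e(U;Q)\le C\Per(U;Q^\circ)$;
\item $e(U;Q)\ge ch$ if $Q$ is a square of side $h$ with $\frac18\le|U\cap Q|/h^2\le\frac78$.
\end{enumerate}
\end{lemma}

\begin{proof}
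Let $W_{a,b}$ be the union of a $2a\times2b$ array of copies of $U\cap Q$, in which neighboring copies are mirror images across their common side. By \eqref{eq:cut}, $J(W_{a,b})<\infty$. For $a\ge2$, take two copies of $W_{a,b}$ shifted horizontally by one period, and exchange them to the right of a vertical line in their overlap. The mismatch is zero, and the results are translates of $W_{a+1,b}$ and $W_{a-1,b}$. So $J(W_{a,b})$ is affine in $a$, and likewise in $b$. Define $e(U;Q)$ by
\[
J(W_{a,b})=4ab\,e(U;Q)+O(a+b).
\]
Invariance and (i) follow from \eqref{eq:cut}. Property (iii) follows from \eqref{eq:crude}, since reflections create no perimeter on the mirror lines.

For (ii), let a generic vertical line cut $Q$ into $Q_1$ and $Q_2$, and fix $b$. Let $A$ and $B$ be the columns of $2b$ copies formed from $Q_1$ and $Q_2$, and let $\bar A,\bar B$ be their mirror images. We write a word for the set obtained by placing columns side by side. Then $W_{a,b}=A\,xyx\cdots yx\,\bar A$, where $x=B\bar B$ occurs $a$ times and $y=\bar AA$ occurs $a-1$ times.

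For words $w,w'$ in $x$ and $y$, align the junction of $Aw\,|\,w'\bar A$ with that of $A\,|\,\bar A$. By genericity the two sets have zero mismatch there. Exchanging their right parts shows that $\kappa(w)=J(Aw\bar A)-J(A\bar A)$ is additive under concatenation. So the slope of $J(W_{a,b})$ in $a$ is $\kappa(x)+\kappa(y)$. Now $Ay^{a-1}\bar A$ is the array for $Q_1$, and $Ax^a\bar A$ is the array for $Q_2$ with two extra columns. By \eqref{eq:cut}, their slopes are $\kappa(y)$ and $\kappa(x)$. This proves (ii).

For (iv), take $K$ from Proposition~\ref{prop:pure} with $\delta=\frac1{10}$ and $L=1$. For $a$ a multiple of $K$, tile the array $nW_{a,a}$ by $(a/K)^2$ squares of side $R=2Khn$, and shrink them by one unit to make them edge-disjoint. If the profile is close enough to $W_{a,a}$, then the conclusion of Proposition~\ref{prop:pure} fails in each of them. Given the other edges, each failure has probability at most $e^{-R}$. Hence $J(W_{a,a})\ge2ha^2/K$.
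\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bulk}]
Let $J(U)<\infty$. Take a generic grid of mesh $h$, and let $U_h$ be the union of the squares that are at least half filled by $U$. Every side of the boundary of $U_h$ lies inside a $2\times2$ block of squares satisfying the hypothesis of (iv). These blocks form four grids, so by (i), (ii) and (iv) there are at most $CJ(U)/h$ of them. Since $U_h\to U$, we obtain
\begin{equation}\label{eq:coercive}
\Per(U)\le CJ(U).
\end{equation}

By (i)--(iii), $e(U;\cdot)$ therefore extends to a Borel measure $\mu_U\le C\Per(U;\cdot)$ of total mass $J(U)$. Its restriction to an open set depends only on $U$ in that set. Where $U$ is a half-plane with normal $\mathbf n$, translation invariance makes $\mu_U$ a multiple $\hat\tau(\mathbf n)$ of length. Extend $\hat\tau$ homogeneously. It has the lattice symmetries, and $J=\Per_{\hat\tau}$ on polygons. Approximating a side by zigzags and using lower semicontinuity gives the triangle inequality, so by \eqref{eq:coercive} $\hat\tau$ is a norm. Approximation by polygons then gives $J\le\Per_{\hat\tau}$ in general.

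For the converse, let $x$ be a point at which $U$ blows up to a half-plane $H$ with normal $\mathbf n$, and at which $\mu_U$ has a density $g(x)$ with respect to $\Per(U;\cdot)$. Almost every point of the reduced boundary is of this kind. There are squares $Q_h$ centered at $x$, with sides $h\to0$, such that the traces of $U$ and $H$ on $\partial Q_h$ differ on a length $o(h)$. Let $\lambda h$ be the length of $\partial H\cap Q_h$.

Fix a polygon $P$ having a side of length $2$ with normal $\mathbf n$. Along the middle of this side, center $N=\lfloor1/(\lambda h)\rfloor$ translates of $Q_h$ with disjoint interiors. In each of them replace $P$ by the translate of $U\cap Q_h$, and call the result $P_h$. By locality and (iii),
\[
J(P_h)\le J(P)+N\big(\mu_U(Q_h)-\hat\tau(\mathbf n)\lambda h+o(h)\big)=J(P)+g(x)-\hat\tau(\mathbf n)+o(1).
\]
Since $P_h\to P$, lower semicontinuity gives $g(x)\ge\hat\tau(\mathbf n)$.
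\end{proof}

\subsection{The boundary}
Write $\hat\tau_0=\hat\tau(1,0)$.

\begin{lemma}\label{lem:boundary}
Proposition~\ref{prop:rate} holds with $\hat\tau$ in place of $\tau$.
\end{lemma}

\begin{proof}
Place $\Lambda_n$ inside a larger free box. The profile outside it is close to $\emptyset$ with high probability, and changing the boundary condition on $\Lambda_n$ costs $e^{Cn}$. So $I(U)=J(U)+O(1)$, and $I$ is finite exactly on the sets of finite perimeter. On these sets put
\[
B(U)=I(U)-\Per_{\hat\tau}(U;\Lambda^\circ).
\]
If $U=V$ near $\partial\Lambda$, an exchange with the larger box gives $I(U)+J(V)=I(V)+J(U)$, that is, $B(U)=B(V)$.

For general $U,V$, let $H_\delta$ equal $U$ within distance $\delta$ of $\partial\Lambda$ and $V$ elsewhere. Then $B(H_\delta)=B(U)$ and $H_\delta\to V$, while
\[
\Per_{\hat\tau}(H_\delta;\Lambda^\circ)\to\Per_{\hat\tau}(V;\Lambda^\circ)+\hat\tau_0\|\tr U-\tr V\|_1 .
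\]
Lower semicontinuity of $I$ gives $B(V)\le B(U)+\hat\tau_0\|\tr U-\tr V\|_1$. Thus $B(U)=b(\tr U)$ for a $\hat\tau_0$-Lipschitz function $b$.

Let $t$ be a finite union of arcs, and let $\gamma=D\cap\partial\Lambda$ for a small rectangle $D$. Represent $t$ by a set of thickness $\delta$, and exchange this set with $\emptyset$ in $D$. The mismatch and the change in perimeter are $O(\delta)$. Letting $\delta\to0$ gives
\[
b(t)-b(t\setminus\gamma)=b(t\cap\gamma)-b(\emptyset).
\]
So $b-b(\emptyset)$ is additive and Lipschitz. Hence $b(t)=b(\emptyset)+\int\theta\,t$ with $|\theta|\le\hat\tau_0$.

The same exchange between two systems shows that $\theta$ is \emph{local}: systems that coincide near an arc have the same $\theta$ on it. It therefore remains to compute $\theta$ for the all-free and all-wired systems, whose rate functions we call $I^0$ and $I^1$. We have $I^0(\emptyset)=I^1(\Lambda)=0$. Given the bound $|\theta|\le\hat\tau_0$, it suffices to show that $I^0(\Lambda)\ge4\hat\tau_0$ and $I^1(\emptyset)\ge4\hat\tau_0$.

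Work again in a larger free box, and condition on events concerning the cells $T$ with $T^+$ outside $\Lambda_n$. The event that most cells of $\Lambda_n$ are wired is increasing, so its conditional probability is at least its probability under free boundary conditions. Conditioning on an empty profile outside gives $J(\Lambda)\le I^0(\Lambda)$. Similarly, the event that most cells of $\Lambda_n$ are free is decreasing. Conditioning on the profile $\Lambda'\setminus\Lambda$ outside, for a larger concentric square $\Lambda'$, gives $J(\Lambda'\setminus\Lambda)\le J(\Lambda')+I^1(\emptyset)$. Both bounds now follow from Proposition~\ref{prop:bulk}.
\end{proof}

The next lemma completes the proof of Proposition~\ref{prop:rate}. It also shows that $\hat\tau$ does not depend on the subsequence.

\begin{lemma}\label{lem:wetting}
$\hat\tau=\nu/2$.
\end{lemma}

\begin{proof}
By symmetry and continuity it is enough to consider $x=(1,a)$ with $a$ rational and $|a|<1$. Let $\pi^0$ be the free measure on $\Lambda_n$. By Lemma~\ref{lem:boundary}, its rate function is $\Per_{\hat\tau}$. Let $B_-,B_0,B_+$ be three consecutive bands in $\Lambda$, from bottom to top, of slope $a$ and height $\delta$, joining the west side to the east side. Let $\mathcal C$ be the event that $nB_0$ contains an open west--east crossing. Then
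\begin{equation}\label{eq:crossing}
e^{-\nu(x)n-o(n)}\le\pi^0(\mathcal C)\le e^{-(\nu(x)-C\delta)n+o(n)}.
\end{equation}
The upper bound is a union bound over the endpoints. For the lower bound, approximate $\phi^0(0\leftrightarrow kx)$ for a large fixed $k$ by the same probability in a large free box, and chain these events by FKG.

With probability at least $e^{-(2\hat\tau(x)+C\delta)n-o(n)}$, the profile is within $\eta$ of $B_0$. On this event, by averaging, some string of adjacent cells running along $nB_0$ has at most $C\eta n/(\delta\ell)+o(n/\ell)$ cells that are not wired. Each wired cell $T$ is surrounded by an open circuit in $T^+$, and the circuits of adjacent cells intersect. Opening the sides of the remaining cells therefore produces $\mathcal C$, at cost $e^{C\eta n/\delta+o(n)}$. Letting $\eta\to0$ and then $\delta\to0$ gives $\nu(x)\le2\hat\tau(x)$.

For the converse, let $W_\pm$ be the increasing event that all but an $\eta$ fraction of the cells with $T^+\subset nB_\pm$ are wired. Given $\mathcal C$ and the topmost crossing $\gamma$ of $nB_0$, the edges below $\gamma$ have wired boundary conditions on $\gamma$. This law dominates their law under $\pi^0(\cdot\mid W_+)$, because $W_+$ depends only on edges above $\gamma$. Hence $\pi^0(W_-\mid\mathcal C)\ge\pi^0(W_-\mid W_+)$, and so
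\[
\pi^0(\mathcal C)\le\frac{\pi^0(W_-)\,\pi^0(W_+)}{\pi^0(W_-\cap W_+)} .
\]
Every set containing the convex set $B_\pm$ has rate at least $\Per_{\hat\tau}(B_\pm)\ge2\hat\tau(x)$. As $\eta\to0$, each factor in the numerator thus has rate at least $2\hat\tau(x)$. The profile $B_-\cup B_0\cup B_+$ shows that the denominator has rate at most $2\hat\tau(x)+C\delta$. With \eqref{eq:crossing}, this gives $\nu(x)\ge2\hat\tau(x)-C\delta$.
\end{proof}

\section{Mixing times from the energy landscape}\label{sec:mixing}

We now prove Theorem~\ref{thm:1}. By \S\ref{sec:decay} and Proposition~\ref{prop:rate}, it remains to show that $\gap=e^{-(\Delta+o(1))n}$ along a subsequence on which the profile has a good rate function $I$. Here $\Phi$ and $\Delta$ are defined as in \eqref{eq:barrier}, with $I$ in place of $\cE_\theta$. Let
\[
B(U,\delta)=\{\omega:\|u_\omega-\mathbf 1_U\|_1<\delta\}.
\]

\subsection*{Sketch of proof}
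The lower bound on $\tmix$ is a bottleneck estimate. For the upper bound, we show that the dynamics equilibrates at subexponential cost among configurations with nearly the same profile. Two such configurations are cut along a fine grid and turned into each other one square at a time. Since their phases match along most of the grid, Lemma~\ref{lem:factor} controls all the intermediate configurations. By compactness, finitely many small balls of profiles carry all the relevant mass. They then behave like the states of a finite chain with energy $nI$.

\subsection{Equilibration at a fixed profile}

\begin{proposition}\label{prop:local}
For every $\eta>0$ there is $\delta_0>0$ such that the following holds for every set $U$ and every $\delta<\delta_0$. For large $n$ and all $f$,
\[
\sum_{\omega,\omega'\in B(U,\delta)}\pi(\omega)\pi(\omega')\big(f(\omega)-f(\omega')\big)^2\le e^{\eta n}\,\pi(B(U,3\delta))\,\cD(f).
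\]
\end{proposition}

\begin{proof}
Fix $\epsilon>0$ and let $N=\lfloor\epsilon n/\ell\rfloor$. Consider the $N$ square grids of mesh $N\ell$ that are diagonal shifts of each other by multiples of $\ell$. Given $\omega,\omega'\in B(U,\delta)$, mark a side with type $t$ if both profiles equal $t$ on the cell above it or to its right, according to its orientation. By averaging, one of the grids has $k\ell\le C\delta n/\epsilon+o(n)$. There are $e^{o(n)}$ grids and markings. So we may fix one with this bound on $k$, and sum only over $\omega,\omega'\in B(U,\delta)\cap G$.

List the faces as $Q_1,\dots,Q_j$, where $j\le C\epsilon^{-2}$, and let $\xi,\xi'$ be the face data of $\omega,\omega'$. Define random configurations $\omega^0=\omega,\omega^1,\dots,\omega^j=\omega'$ as follows. The configuration $\omega^i$ uses $\xi'$ in the first $i$ faces and $\xi$ in the others. A marked sleeve whose two faces both come from $\omega$, or both from $\omega'$, keeps its filling from that configuration. Any other marked sleeve is filled with an independent sample from $\phi_\sigma$, and we use the same sample at all the steps where this is needed. Then $\omega^{i-1}$ and $\omega^i$ agree outside a square $B_i$ of side $2\epsilon n$.

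Let $\bar\xi$ be the face data not used in $\omega^i$, and note that $(\omega^i,\bar\xi)$ determines $(\xi,\xi')$. Apply Lemma~\ref{lem:factor} to $\omega$ and $\omega'$, sum out the unused fillings, and apply the lemma again. This shows that the weights $\pi(\omega)\pi(\omega')$ give the pair $(\omega^i,\bar\xi)$ a mass of at most $e^{Ck\ell+o(n)}\pi(\omega^i)\pi(\bar\xi)$. Every filling of $\bar\xi$ lies in $B(U,3\delta)$. So the marginal of $\omega^i$ is at most
\[
e^{Ck\ell+o(n)}\,\pi(B(U,3\delta))\cdot\pi .
\]

Put $g_i=f-\E_{B_i}f$. As $\E_{B_i}f$ takes the same value at $\omega^{i-1}$ and $\omega^i$,
\[
\big(f(\omega)-f(\omega')\big)^2\le2j\sum_{i=1}^j\big(g_i(\omega^{i-1})^2+g_i(\omega^i)^2\big).
\]
By the bound on the marginals and Lemma~\ref{lem:block}, the sum in the statement is at most $e^{C(\delta/\epsilon+\epsilon)n+o(n)}\pi(B(U,3\delta))\cD(f)$. Choose $\epsilon$ small, and then $\delta_0$.
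\end{proof}

\subsection{Upper and lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We begin with the upper bound on $\tmix$. Fix $\eta>0$. The estimates below hold for large $n$, uniformly in $f$. For each $U$ with $I(U)<\infty$, use the LDP to choose $\delta_U<\delta_0$ with $\pi(B(U,3\delta_U))\le e^{-(I(U)-\eta)n}$. Write $B_U=B(U,\delta_U)$ and $f_U=\E_\pi[f\mid B_U]$. Since $\pi(B_U)\ge e^{-(I(U)+\eta)n}$, Proposition~\ref{prop:local} gives
\begin{equation}\label{eq:ball}
\int_{B_U}(f-f_U)^2\,d\pi\le e^{3\eta n}\cD(f).
\end{equation}

Suppose that $I(W)\le h$ and $|W\triangle U|<\delta_U$. Then $B_U\cap B_W$ contains a ball around $W$, so it has probability at least $e^{-(h+\eta)n}$. By \eqref{eq:ball}, $(f_U-f_W)^2\le4e^{(h+4\eta)n}\cD(f)$. Two points of the same connected component of $\{I\le h\}$ are joined by a finite chain of such pairs. Let $U_*$ be a minimizer of $I$, and take $h=I(U)+\Delta+\eta>\Phi(U,U_*)$. We obtain
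\[
(f_U-f_{U_*})^2\le C_U\,e^{(I(U)+\Delta+5\eta)n}\cD(f),
\]
with $C_U$ independent of $n$ and $f$. Setting $g=f-f_{U_*}$ and using \eqref{eq:ball} again,
\begin{equation}\label{eq:ball2}
\int_{B_U}g^2\,d\pi\le C_U'\,e^{(\Delta+6\eta)n}\cD(f).
\end{equation}

It remains to control configurations of very small probability. Partition the edges into $O(\epsilon^{-2})$ blocks $B_i$ using a grid of mesh $\epsilon n$, and let $P=\prod_i\E_{B_i}$. For small $\epsilon$, Lemma~\ref{lem:block} gives
\[
\|g-Pg\|\le\sum_i\|g-\E_{B_i}g\|\le e^{\eta n/2}\cD(f)^{1/2}.
\]
By finite energy, $P(\omega,\cdot)$ and $\pi$ are both within a factor $e^{Cn/\epsilon}$ of the product of the free measures on the blocks. Hence $\|Pg\|_\infty\le e^{L_0n}\|g\|$, where $L_0$ depends only on $\eta$ and $q$.

The set $\{I\le2L_0+2\}$ is compact, so it is covered by finitely many of the balls of profiles chosen above. The event $Y$ that $\omega$ lies in none of the corresponding $B_U$ has $\pi(Y)\le e^{-(2L_0+1)n}$. Therefore
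\[
\int_Yg^2\,d\pi\le2e^{\eta n}\cD(f)+2e^{-n}\|g\|^2 .
\]
Adding \eqref{eq:ball2} over the cover gives $\Var_\pi f\le\|g\|^2\le e^{(\Delta+7\eta)n}\cD(f)$, as required.

For the lower bound on $\tmix$, take $U,V$ and $h$ with $\max\{I(U),I(V)\}\le h<\Phi(U,V)$. If there are none, then $\Delta=0$ and there is nothing to prove. The points $U,V$ lie in different components of the compact set $\{I\le h\}$. So this set splits into two compact sets $K_1\ni U$ and $K_2\ni V$ at some distance $3\delta>0$. Let $S=\{\omega:\dist(u_\omega,K_1)\le3\delta/2\}$. One edge changes the profile by $o(1)$, so a transition between $S$ and $S^c$ requires $\dist(u_\omega,K_1)\in[\delta,2\delta]$. This closed set of profiles misses $\{I\le h\}$, and hence $\cD(\mathbf 1_S)\le e^{-hn+o(n)}$. On the other hand,
\[
\Var_\pi\mathbf 1_S\ge\tfrac12\min\{\pi(S),\pi(S^c)\}\ge e^{-\max\{I(U),I(V)\}n-o(n)} .
\]
Optimizing over $U$, $V$ and $h$ gives $\gap\le e^{-\Delta n+o(n)}$.
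\end{proof}

\begin{remark}[The critical window]\label{rem:window}
Let $p/(1-p)=\sqrt q\,e^{\lambda/n}$ for a fixed $\lambda\in\mathbb R$, which tilts $\pi$ by $e^{\lambda|\omega|/n}$. Then Theorem~\ref{thm:1} holds with $\cE_\theta(U)-2\lambda\rho|U|$ in place of $\cE_\theta(U)$, where $\rho=\phi^1(\omega_e=1)-\phi^0(\omega_e=1)$.

To see this, work at $p_c$. A wired cell $T$ is surrounded by an open circuit in $T^+$. Given the outermost one, the law in $T$ lies between $\phi^1$ and the wired measure on $T$, and under both of these the edge density converges in probability to $\phi^1(\omega_e=1)$. The dual statement holds for free cells. There are of order $n^{4/3}$ cells, so a binomial bound shows that a fixed positive fraction of them have the wrong density only with probability $\exp(-c'n^{4/3})$. Thus $|\omega|/n^2$ is exponentially equivalent to a continuous affine function of the profile, and Varadhan's lemma gives the tilted LDP. Lemma~\ref{lem:factor} survives the tilt, which is a product over edges, because the sleeves contain $o(n^2)$ edges. The proofs in this section then apply unchanged.
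\end{remark}

\section{Piecewise and homogeneous boundary conditions}\label{sec:examples}

\subsection{Piecewise boundary conditions}
By finite energy, $o(n)$ boundary vertices do not affect the LDP. So in the setting of Theorem~\ref{thm:2}, Proposition~\ref{prop:rate} shows that every subsequential rate function equals, up to a constant,
\[
\cE(U)=\Per_\tau(U;\Lambda^\circ)+\tau_0\int_{\partial\Lambda}|\tr U-\mathbf 1_{\rm red}| .
\]

A \emph{network} is a finite multigraph of segments in $\Lambda$ whose vertices of odd degree are the $2m$ given points. Its $\tau$-length is denoted $|\sG|$, and we subdivide segments freely. A polygonal set $U$ defines a network $\sG(U)$ with $|\sG(U)|=\cE(U)$, namely $\partial U\cap\Lambda^\circ$ together with the part of $\partial\Lambda$ where $\tr U\ne\mathbf 1_{\rm red}$. Conversely, a network $\sG$ and the red arcs together bound a polygonal set $U(\sG)$ modulo $2$. This set depends continuously on the positions of the vertices, and $\sG(U(\sG))\subset\sG$. Let $U_\sM$ be the set obtained in this way from the chords of a matching $\sM$.

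Every network splits into closed trails and $m$ trails joining the given points in pairs. We say that it \emph{carries} the resulting matching $\sM$, and then $|\sM|\le|\sG|$. A network carries every matching carried by a network contained in it.

\begin{claim}\label{claim:network}
Let $\sG$ carry $\sM$ and $\sM'$. Then $\Phi(U(\sG),U_\sM)\le|\sG|$ and $\Psi(\sM,\sM')\le|\sG|$.
\end{claim}

\begin{proof}
Move each open trail to its chord, and each closed trail to a point, by a linear homotopy. The length is convex along the homotopy, so it never exceeds $|\sG|$. This gives the first bound.

For the second, add a half-edge at each of the $2m$ points. A splitting into trails is then a pairing of the half-edges at every vertex, and any two splittings are related by successive switches of two pairs at one vertex. A switch changes the matching only if it involves two different open trails. In that case $\sG$ carries all three pairings of their four endpoints, and the crossing one is adjacent to the other two.
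\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $\Delta'$ be the maximum in the statement. By Theorem~\ref{thm:1}, we must show that the barrier $\Delta$ of $\cE$ equals $\Delta'$.

Let $\cE(U)<\infty$, and approximate $U$ by polygonal sets $U_j$ with $\cE(U_j)\to\cE(U)$. Some matching $\sM$ is carried by infinitely many of the $\sG(U_j)$. Then $|\sM|\le\cE(U)$, and $\Phi(U,U_\sM)\le\cE(U)$ by Claim~\ref{claim:network}, since components of sublevel sets are closed. Two crossing chords intersect, so the chords of a matching carry every matching obtained by uncrossing two of them. By the claim again, $\Phi(U_\sM,U_{\sM'})\le\Psi(\sM,\sM')$ for all $\sM,\sM'$. Together these facts give $\Delta\le\Delta'$.

Since $\cE(U_\sM)\le|\sM|$, the reverse inequality follows once we show that
\begin{equation}\label{eq:minmax}
\Psi(\sM,\sM')\le\max\{|\sM|,|\sM'|,\Phi(U_\sM,U_{\sM'})\}.
\end{equation}
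Let $h$ exceed the right-hand side. For every $\delta>0$ there is a finite sequence of polygonal sets from $U_\sM$ to $U_{\sM'}$, all of energy at most $h$, with consecutive terms within $\delta$ in $L^1$. Let $U,V$ be consecutive terms. Choose a grid of mesh $\sqrt\delta$, in general position, that meets $U\triangle V$ in a length at most $C\sqrt\delta$. Replace $U$ by $V$ one square at a time, starting with the squares in which $\sG(V)$ is shorter than $\sG(U)$. Every intermediate set then has energy at most $h+C\sqrt\delta$.

Two successive intermediate sets $W,W'$ differ only in one square $Q$. Both $\sG(W)$ and $\sG(W\setminus Q)$ are contained in the network formed by $\sG(W)$ and two copies of $\partial(Q\cap\Lambda)$, and the same holds for $W'$. Also $W\setminus Q=W'\setminus Q$. By Claim~\ref{claim:network}, all the matchings carried along the way are joined by paths of matchings of length at most $h+C\sqrt\delta$. At the two ends, $\sG(U_\sM)$ and $\sG(U_{\sM'})$ are contained in the chords of $\sM$ and of $\sM'$. Letting $\delta\to0$ proves \eqref{eq:minmax}.

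For $m=2$ there are three matchings. The crossing one is the longest, and it is the only neighbor of each of the other two. This gives the four-point formula.
\end{proof}

\begin{corollary}\label{cor:dichotomy}
If $m\le1$, or if all the points lie on one side of $\Lambda$, then $\Delta=0$. If the unit ball of $\nu$ is strictly convex, then $\Delta>0$ in all other cases.
\end{corollary}

\begin{proof}
The case $m\le1$ is immediate. For four points on a line, the crossing and nested pairings have equal length and the third pairing is shorter. So if all the points lie on one side, every matching descends, without any increase in length, to the unique one with no crossing or nested chords.

Now assume strict convexity. Replacing two non-crossing chords by the crossing pair strictly increases the length unless the two chords meet, that is, unless they are nested on one side. Suppose that $m\ge2$ and that the points are not all on one side. The two matchings that pair cyclic neighbors then contain no such nested chords. Both are therefore strict local minima of the length, so $\Delta>0$.
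\end{proof}

\subsection{Homogeneous boundary conditions}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
By Theorem~\ref{thm:1}, we must decide when $\Delta(\theta)>0$. Taking complements, we may assume that $\theta\le0$. Let $\theta_*=\tau(1,1)/2=\nu(1,1)/4$. By symmetry and convexity, $\tau(y)\ge\theta_*(|y_1|+|y_2|)$. Hence, for a smooth vector field $F$ with values in $[-\theta_*,\theta_*]^2$, the divergence theorem gives
\begin{equation}\label{eq:calibration}
\Per_\tau(U;\Lambda^\circ)\ge\int_U\operatorname{div}F-\int_{\partial\Lambda}(F\cdot\mathbf n_\Lambda)\tr U ,
\end{equation}
where $\mathbf n_\Lambda$ is the outer normal of $\Lambda$.

Suppose $|\theta|<\theta_*$. With $F(x)=\theta_*(1-2x_1,1-2x_2)$, \eqref{eq:calibration} reads $\theta_*\int\tr U\le\Per_\tau(U;\Lambda^\circ)+4\theta_*|U|$. By the relative isoperimetric inequality, for $|U|\le\frac12$,
\[
\cE_\theta(U)\ge(1-|\theta|/\theta_*)\,c\sqrt{|U|}-4|\theta||U| .
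\]
So $\cE_\theta$ is bounded below by a positive constant on the sets of some small area $a$. Every connected family containing $\emptyset$ and $\Lambda$ contains a set of area $a$, while $\cE_\theta(\emptyset)=0\ge\cE_\theta(\Lambda)$. Thus $\Delta(\theta)>0$.

Suppose $|\theta|\ge\theta_*$, and let $T_t=\{x\in\Lambda:x_1+x_2<t\}$. With $F=(\theta_*,\theta_*)$, \eqref{eq:calibration} gives $\cE_\theta(W)\ge\int(\theta-F\cdot\mathbf n_\Lambda)\tr W$, with equality for $W=T_t$. The factor $\theta-F\cdot\mathbf n_\Lambda$ is nonpositive, so $\cE_\theta(T_t)\le\cE_\theta(W)$ for all $W\subset T_t$. By submodularity, for every $U$,
\[
\cE_\theta(U\cup T_t)\le\cE_\theta(U)+\cE_\theta(T_t)-\cE_\theta(U\cap T_t)\le\cE_\theta(U).
\]
The path $t\mapsto U\cup T_t$, $0\le t\le2$, thus joins $U$ to $\Lambda$ without exceeding the energy of $U$. Hence $\Delta(\theta)=0$.
\end{proof}

\begin{remark}\label{rem:periodic}
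Suppose that the red vertices follow the same periodic pattern on each side, read clockwise. By the locality of $\theta$ and covariance under lattice isometries, every subsequential contact energy is constant. If the vertices of a pattern of period $P$ are turned red one at a time, then by finite energy $\theta$ moves from $\tau_0$ to $-\tau_0$ in steps of size $O(1/P)$. So both regimes of Theorem~\ref{thm:3} occur for every $q>4$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AY} K.~S. Alexander and N.~Yoshida. The spectral gap of the 2-D stochastic Ising model with mixed boundary conditions. \emph{J. Stat. Phys.} 104, 2001.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

\bibitem{BD} V.~Beffara and H.~Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. \emph{Probab. Theory Related Fields} 153, 2012.

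\bibitem{Bod} T.~Bodineau. The Wulff construction in three and more dimensions. \emph{Comm. Math. Phys.} 207, 1999.

\bibitem{BIV} T.~Bodineau, D.~Ioffe and Y.~Velenik. Winterbottom construction for finite range ferromagnetic models: an $L_1$-approach. \emph{J. Stat. Phys.} 105, 2001.

\bibitem{BCT} C.~Borgs, J.~T. Chayes and P.~Tetali. Tight bounds for mixing of the Swendsen--Wang algorithm at the Potts transition point. \emph{Probab. Theory Related Fields} 152, 2012.

\bibitem{CP} R.~Cerf and \'A.~Pisztora. On the Wulff crystal in the Ising model. \emph{Ann. Probab.} 28, 2000.

\bibitem{CGMS} F.~Cesi, G.~Guadagni, F.~Martinelli and R.~H. Schonmann. On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point. \emph{J. Stat. Phys.} 85, 1996.

\bibitem{DGOa} M.~Dober, A.~Glazman and S.~Ott. Discontinuous transition in 2D Potts: I. Order-disorder interface convergence. arXiv:2502.04129.

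\bibitem{DGOb} M.~Dober, A.~Glazman and S.~Ott. Discontinuous transition in 2D Potts: II. Wetting and Brownian watermelon. arXiv:2604.21669.

\bibitem{DGHMT} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu and V.~Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.

\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349, 2017.

\bibitem{ES} R.~G. Edwards and A.~D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D} 38, 1988.

\bibitem{FK} J.~Feng and T.~G. Kurtz. \emph{Large Deviations for Stochastic Processes}. American Mathematical Society, 2006.

\bibitem{FM} I.~Fonseca and S.~M\"uller. Quasi-convex integrands and lower semicontinuity in $L^1$. \emph{SIAM J. Math. Anal.} 23, 1992.

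\bibitem{FL} J.~Fr\"ohlich and E.~H. Lieb. Phase transitions in anisotropic lattice spin systems. \emph{Comm. Math. Phys.} 60, 1978.

\bibitem{GG} S.~Ganguly and R.~Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

\bibitem{GLa} R.~Gheissari and E.~Lubetzky. Mixing times of critical two-dimensional Potts models. \emph{Comm. Pure Appl. Math.} 71, 2018.

\bibitem{GLb} R.~Gheissari and E.~Lubetzky. The effect of boundary conditions on mixing of 2D Potts models at discontinuous phase transitions. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{Gr} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{HKS} R.~Holley, S.~Kusuoka and D.~Stroock. Asymptotics of the spectral gap with applications to the theory of simulated annealing. \emph{J. Funct. Anal.} 83, 1989.

\bibitem{HW} W.~Hurewicz and H.~Wallman. \emph{Dimension Theory}. Princeton University Press, 1941.

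\bibitem{JS} M.~Jerrum and A.~Sinclair. Approximating the permanent. \emph{SIAM J. Comput.} 18, 1989.

\bibitem{Mag} F.~Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.

\bibitem{Mar} F.~Martinelli. On the two-dimensional dynamical Ising model in the phase coexistence region. \emph{J. Stat. Phys.} 76, 1994.

\bibitem{MMRS} A.~Messager, S.~Miracle-Sol\'e, J.~Ruiz and S.~Shlosman. Interfaces in the Potts model II: Antonov's rule and rigidity of the order disorder interface. \emph{Comm. Math. Phys.} 140, 1991.

\bibitem{Pitts} J.~T. Pitts. \emph{Existence and Regularity of Minimal Surfaces on Riemannian Manifolds}. Princeton University Press, 1981.

\bibitem{SW} R.~H. Swendsen and J.-S. Wang. Nonuniversal critical dynamics in Monte Carlo simulations. \emph{Phys. Rev. Lett.} 58, 1987.

\bibitem{Ul} M.~Ullrich. Swendsen--Wang is faster than single-bond dynamics. \emph{SIAM J. Discrete Math.} 28, 2014.

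\end{thebibliography}

\end{document}
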